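\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{openproblem}{Open problem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\Sph}{\mathbb S}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\X}{\mathcal X}
\newcommand{\E}{\mathcal E}
\newcommand{\Ret}{\mathcal R}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}

\title[Traces of Sobolev mappings of every order]{Traces of fractional, higher-order and weighted Sobolev mappings into a manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
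For every $1\le p<\infty$ and every $s>1/p$, we determine the compact manifolds $\M$ and $\N$ for which the trace operator maps $W^{s,p}(\M,\N)$ onto $B^{s-1/p}_{p,p}(\partial\M,\N)$. We do the same for weighted Sobolev spaces of every integer order, and we describe the normal derivatives that a map in $W^{k,p}(\M,\N)$ can have on the boundary when $p>1$. This answers two questions of Mironescu and Van Schaftingen. A complete characterization was previously available for $W^{1,p}$.
\end{abstract}

\maketitle

\section{Introduction}

Let $m\ge2$, let $\Omega=\B^{m-1}\times(0,1)$, with points written $(x,t)$, and let $\Gamma\simeq\B^{m-1}$ be the bottom of this cylinder. Fix $1\le p<\infty$ and $\sigma>0$. In the linear theory of traces \cite{Gag,Usp,MR,Tri}, the Besov space $B^\sigma_{p,p}(\Gamma)$, which is $W^{\sigma,p}(\Gamma)$ when $\sigma$ is not an integer, is the space of boundary values of each of the following spaces $\X$:
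\begin{itemize}
\item[(U)] the space $W^{s,p}(\Omega)$, where $s=\sigma+1/p$;
\item[(W)] the weighted space $W^{k,p}_\gamma(\Omega)$, where $k>\sigma$ is an integer, $\gamma=(k-\sigma)p-1$, and
\[
\|U\|_{W^{k,p}_\gamma}^p=\sum_{i=0}^k\int_\Omega t^\gamma|D^iU|^p .
\]
\end{itemize}

Let $\N\subset\R^\nu$ be a compact connected smooth manifold without boundary, and let $\X(\Omega,\N)$ and $B^\sigma_{p,p}(\Gamma,\N)$ consist of the maps that take their values in $\N$ almost everywhere. The trace operator sends the first set into the second. We say that $\X(\Omega,\N)$ has the \emph{extension property} when it is onto.

For $\X=W^{1,p}$ the question is settled. \textsc{Bethuel} and \textsc{Demengel} \cite{BD} proved the extension property for $p\ge m$. When $1<p<m$, the group $\pi_{\fl p-1}(\N)$ has to be trivial \cite{HL,BD}, and the lower homotopy groups have to be finite (\textsc{Bethuel} \cite{Bet}; see also \cite{BD,MVS}). \textsc{Hardt} and \textsc{Lin} \cite{HL} constructed extensions when all these groups are trivial, and \textsc{Mironescu} and \textsc{Van Schaftingen} \cite{MVS} allowed a finite fundamental group. Finally, \textsc{Van Schaftingen} \cite{VS} proved that the necessary conditions are sufficient.

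For other spaces, the available general tool has been the singular projection of \cite{HL}; see \cite{Gas,Vin} and, for its exact range of validity, \cite{Det}. It requires the first homotopy groups of $\N$ to vanish. The weighted first-order problem and the second-order problem are the last two open problems in \cite{MVS}.

Our first result covers the whole Sobolev scale.\footnote{Since $\N$ is connected, $\pi_0(\N)$ is trivial. Conditions on an empty list of groups are void.}

\begin{theorem}\label{thm:U}
Let $1\le p<\infty$ and $s>1/p$. If $sp\ge m$, then $W^{s,p}(\Omega,\N)$ has the extension property. If $sp<m$, it has the extension property if and only if
\[
\pi_1(\N),\dots,\pi_{\fl{sp}-2}(\N)\text{ are finite}\quad\text{and}\quad\pi_{\fl{sp}-1}(\N)\text{ is trivial}.
\]
\end{theorem}

In the weighted spaces, the answer takes two forms.

\begin{theorem}\label{thm:W}
Let $1\le p<\infty$, let $k>\sigma>0$ with $k$ an integer, and let $\gamma=(k-\sigma)p-1$. If $\sigma p\ge m-1$, then $W^{k,p}_\gamma(\Omega,\N)$ has the extension property. If $\sigma p<m-1$, it has the extension property if and only if
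\begin{enumerate}
\item[a)] $\pi_1(\N),\dots,\pi_{\fl{\sigma p}-1}(\N)$ are finite, and
\item[b)] either $\pi_{\fl{\sigma p}}(\N)$ is trivial or $\fl{kp}=\fl{\sigma p}$.
\end{enumerate}
\end{theorem}

The homotopy groups of order larger than $\sigma p$ thus play no role, however large $kp$ may be. For instance, $W^{k,p}_\gamma(\Omega,\Sph^2)$ has the extension property whenever $\sigma p<2$, although $\pi_2(\Sph^2)$ and $\pi_3(\Sph^2)$ are infinite. The proof also shows that, when a) holds and $\pi_{\fl{\sigma p}}(\N)$ is trivial, the extensions in Theorems \ref{thm:U} and \ref{thm:W} can be taken \emph{smooth in the open cylinder}.

\medbreak
We next replace $(\Omega,\Gamma)$ by $(\M,\partial\M)$, where $\M$ is a compact smooth $m$-dimensional manifold with non-empty boundary. Now $t$ is a collar coordinate, extended to a positive smooth function in the interior. We fix a smooth triangulation of $\M$ and write $A^{(i)}$ for the $i$-skeleton of a complex $A$. To treat both families of spaces together, set
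\[
\alpha=\sigma p,\qquad q=\begin{cases}sp&\text{in case (U)},\\ kp&\text{in case (W)},\end{cases}\qquad j=\fl\alpha,\qquad \ell=\fl q .
\]
Note that $\alpha<q$, and that $\ell=j+1$ in case (U).

\begin{theorem}\label{thm:M}
The space $\X(\M,\N)$ has the extension property if and only if
\begin{equation}\label{ext}
\text{every continuous map $(\partial\M)^{(j)}\to\N$ extends continuously to $\M^{(\ell)}$}
\end{equation}
and, in case $\alpha<m-1$, the groups $\pi_1(\N),\dots,\pi_{j-1}(\N)$ are finite.
\end{theorem}

For $\X=W^{1,p}$, this is due to \cite{BD} when $p\ge m$ and to \cite{VS} when $p<m$; the necessity of \eqref{ext} goes back to \cite{BD,Iso}. In all three theorems, when $\alpha<m-1$, the extension $U$ of $u$ that we construct satisfies
\begin{equation}\label{affine}
\|U\|_\X^p\le C\bigl(1+\|u\|^p_{B^\sigma_{p,p}}\bigr).
\end{equation}

\medbreak
The second-order problem in \cite{MVS} also prescribes the normal derivative. The following result, valid on the cylinder and on $\M$, reduces this problem to the previous ones.

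\begin{theorem}\label{thm:C}
Let $k\ge2$ be an integer and $1<p<\infty$. Given $v_0,\dots,v_{k-1}:\Gamma\to\R^\nu$, there exists $U\in W^{k,p}(\Omega,\N)$ with $\tr\partial_t^iU=v_i$ for $0\le i\le k-1$ if and only if
\begin{enumerate}
\item[a)] $v_0$ is the trace of a map in $W^{k,p}(\Omega,\N)$;
\item[b)] $v_i\in W^{k-i-1/p,p}\cap L^{(kp-1)/i}$ for $1\le i\le k-1$;
\item[c)] for almost every $x\in\Gamma$, some smooth curve $c$ in $\N$ satisfies $c^{(i)}(0)=v_i(x)$ for $0\le i\le k-1$.
\end{enumerate}
\end{theorem}

For $k=2$, the normal derivative must therefore be a tangent field along $v_0$ of class $W^{1-1/p,p}\cap L^{2p-1}$. The last integrability condition is a true restriction exactly when $2p<m$. For $k=2$ its exponent is the one found by \textsc{Denk}, \textsc{Gmeineder} and \textsc{Stephan} \cite{DGS} for the traces of $W^{1,p}\cap L^{2p}$, and our truncation argument is a variant of theirs.

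\medbreak
The obstructions in Section \ref{sec:obs} adapt those of \cite{HL,BD,Bet,MVS}. The construction in Section \ref{sec:con} shares with \cite{VS} the division of a half-space into good and bad cubes, and the use of finite homotopy groups to bound Lipschitz constants. It has two further ingredients. First, we work on a single Whitney complex, and we solve the topological problem there by comparison with the boundary datum itself on a generic $(j-1)$-skeleton. The oscillation estimate that allows this is in the spirit of the lifting theorem of \cite{MVS2}. Second, when $\ell\ge j+2$, the resulting map has interior singularities of infinite energy. We expel them through the boundary along oblique lines, at a cost that is only logarithmic in the ratio of scales.

We do not address the following question; for $W^{1,p}$, see \cite{Whi,Iso,MazVS,VS}.

\begin{openproblem}
Describe the traces of $\X(\Omega,\N)$ when the extension property fails.
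\end{openproblem}

\section{Linear estimates and skeletons}

We write $n=m-1$ and fix $P>\max(p,q)$. For $0<\beta<P$ and a domain $A$ of dimension $d$, the Gagliardo energy of $W^{\beta/P,P}(A)$ is
\[
\E_\beta(Z)=\E_\beta(Z,A)=\iint_{A\times A}\frac{|Z(y)-Z(z)|^P}{|y-z|^{d+\beta}}\,dy\,dz .
\]
We fix $\delta>0$ and $\Pi\in C_c^\infty(\R^\nu,\R^\nu)$ such that $\Pi$ is the nearest point projection onto $\N$ within distance $10\delta$ of $\N$. Two $\N$-valued maps that are $10\delta$-close are then homotopic relative to the set where they agree. We denote by $\phi$ a nonnegative mollifier supported in the unit ball, and put $\phi_r=r^{-d}\phi(\cdot/r)$ on $\R^d$. Unless stated otherwise, constants do not depend on the boundary datum. We use freely the homotopy extension property and the cellular approximation theorem \cite{Hat}.

Our spaces do not depend on the metric of $\M$. We may thus assume that $\M\subset\R^d\times[0,\infty)$ and that $t$ is the last coordinate. After a dilation, we may also assume that, with $L=200\sqrt d$,
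\[
\M\cap\{t\le L\}=\partial\M\times[0,L],
\]
and that the nearest point projection $\varpi$ onto $\M$ is smooth within distance $L/2$. For $0\le t\le L/2$ we have $\varpi(x,t)=(\varpi'(x),t)$, and we define $\varpi$ by this formula for $t<0$.

We rely on the following classical facts. Here $[\,\cdot\,]_\X$ is the top-order seminorm.
\begin{itemize}
\item[(L1)] If $u\in B^\sigma_{p,p}(\R^n)$ and $V(x,t)=\phi_t*u(x)$, then $\int t^{(k-\sigma)p-1}|D^kV|^p\le C\|u\|^p_{B^\sigma_{p,p}}$ for every integer $k>\sigma$ \cite{Usp,MR}. The sign of $\phi$ is irrelevant here.
\item[(L2)] One has $\|Z\|_\X\le C([Z]_\X+\|Z\|_\infty)$, and $W^{k,p}_\gamma\subset W^{k-\gamma/p,p}$ for $0\le\gamma<kp$.\footnote{For all $p\ge1$, Hardy's inequality reduces the embedding to the case $k=1$ and $0<\gamma<p$. That case follows by joining $y$ to $y+h$ by a path that goes up by $2|h|$, then across, then down, and using Hardy's inequality again.}
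\item[(L3)] If $1<sp<P$ and $p<P$, then $\E_{sp}(Z)\le C\|Z\|^p_{W^{s,p}}\|Z\|_\infty^{P-p}$ \cite{BM}.
\end{itemize}
For any integer $k>\sigma$, the space $B^\sigma_{p,p}(\R^n)$ is normed by $\|u\|_p^p+\int_{|h|\le1}\|\Delta_h^ku\|_p^p\,|h|^{-n-\alpha}dh$. Hence
\begin{equation}\label{besov}
\|u\|^{p'}_{B^{\alpha/p'}_{p',p'}}\le C\|u\|^p_{B^\sigma_{p,p}}\|u\|_\infty^{p'-p}\qquad\text{for }p'\ge p.
\end{equation}
In particular $\E_\alpha(u)\le C\|u\|^p_{B^\sigma_{p,p}}$ for $\N$-valued maps.

\begin{lemma}\label{lem:V}
Let $(\Omega,\Gamma)$ be the cylinder or $(\M,\partial\M)$, and let $u\in B^\sigma_{p,p}(\Gamma,\N)$. There is a map $V$ into $\R^\nu$, smooth where $t>0$, such that $|D^iV|\le C_it^{-i}$ for $i\ge0$, the map $\Pi\circ V\in\X$ has trace $u$, and
\[
\|\Pi\circ V\|_\X^p+\int_{\Gamma\times(0,1)}|V-u|^Pt^{-\alpha-1}\le C\bigl(1+\|u\|^p_{B^\sigma_{p,p}}\bigr).
\]
If $\alpha\ge n$, then $\dist(V(\cdot,t),\N)\to0$ uniformly as $t\to0$.
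\end{lemma}

\begin{proof}
On the cylinder, extend $u$ to a bounded compactly supported function in $B^\sigma_{p,p}(\R^n)$ and take $V=\phi_t*u$. By Jensen's inequality, the integral in the statement is at most $C\E_\alpha(u)$. Let $k$ be the given integer in case (W), and any integer $k\ge s$ in case (U). Put $\gamma=kp-\alpha-1$. The chain rule gives $|D^k(\Pi\circ V)|\le C\sum_{i=1}^k|D^iV|^{k/i}$. We apply (L1) with the exponents $p'=kp/i$ and $\alpha/p'<i$, and then \eqref{besov}, to get
\[
\int t^\gamma|D^iV|^{kp/i}\le C\|u\|^p_{B^\sigma_{p,p}} .
\]
The estimate follows from (L2). If $\alpha\ge n$, then $u$ has vanishing mean oscillation, which gives the last assertion. On $\M$, patch these local extensions with a partition of unity on $\partial\M$ and a cutoff in $t$. The bounds persist because $V$ is bounded and $t^\gamma$ is integrable.
\end{proof}

Let now $O\subset\R^d$ be open, let $u:O\to\N$ satisfy $\E_\beta(u)<\infty$, and write $u_r=\phi_r*u$. For a closed dyadic cube $I$ of side $r_I\le1$, let $\omega_I$ be the average of $|u(y)-u(z)|$ over $B_I\times B_I$, where $B_I$ is the concentric ball of radius $3\sqrt d\,r_I$. We only consider cubes with $B_I\subset O$. Then
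\begin{gather}
\dist(u_r(x),\N)+|u_r(x)-u_{r'}(x)|\le C\omega_I\qquad\text{for }x\in I,\ r,r'\in[r_I/2,2r_I],\label{om1}\\
\sum_Ir_I^{d-\beta}\omega_I^P\le C\E_\beta(u).\label{om2}
\end{gather}
The second estimate follows from Jensen's inequality, since the sum of $r_I^{-d-\beta}$ over the cubes with $y,z\in B_I$ is at most $C|y-z|^{-d-\beta}$.

\begin{lemma}\label{lem:gen}
\emph{(i)} Let $A\subset O$ be a finite union of Lipschitz images of closed cubes of dimension at most $\beta$. For almost every $\xi$ with $A+\xi\subset O$, we have $\dist(u_r,\N)\to0$ uniformly on $A+\xi$ as $r\to0$.

\emph{(ii)} Let $0\le i<\beta$ be an integer, and let $K$ be a finite union of cubes of the unit grid whose $10\sqrt d$-neighbourhood lies in $O$. For dyadic $r\le1$, let $\mathcal F_r$ be the set of faces of dimension at most $i$ of the grid of mesh $r$ in $K$. For $\xi$ in a subset of $[0,1]^d$ of positive measure, $u_r(\cdot+\xi)$ converges uniformly on each of these faces, along dyadic $r\to0$, to an $\N$-valued map $u^*$, and
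\[
\sum_rr^{d-\beta}\sum_{F\in\mathcal F_r}\sup_F|u^*-u_r(\cdot+\xi)|^P\le C\E_\beta(u).
\]
\end{lemma}

\begin{proof}
(i) The set of $\xi$ such that $A+\xi$ meets $I$ has measure at most $Cr_I^{d-\beta}$. By \eqref{om2}, the sum of $\omega_I^P$ over the cubes that meet $A+\xi$ is finite for almost every $\xi$. We conclude by \eqref{om1}.

(ii) For $F\in\mathcal F_r$, let
\[
o_{F,r}(\xi)=\sum_{r'\le r}\max\{\omega_I:\ r_I=r',\ I\cap(F+\xi)\ne\emptyset\}.
\]
By \eqref{om1}, if this is finite, then the convergence holds on $F$ and $|u^*-u_r(\cdot+\xi)|\le Co_{F,r}(\xi)$ there. Take $0<\varepsilon<\beta-i$. By H\"older's inequality, $o_{F,r}^P\le C\sum(r/r_I)^\varepsilon\omega_I^P$, where the sum is over the cubes with $r_I\le r$ that meet $F+\xi$. For fixed $I$, the number of $F\in\mathcal F_r$ such that $F+\xi$ meets $I$ has average over $\xi$ at most $C(r_I/r)^{d-i}$. Thus
\[
\int_{[0,1]^d}\sum_rr^{d-\beta}\sum_{F\in\mathcal F_r}o_{F,r}^P\,d\xi\le C\sum_Ir_I^{d-\beta}\omega_I^P\sum_{r\ge r_I}(r/r_I)^{i+\varepsilon-\beta}\le C\E_\beta(u).\qedhere
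\]
\end{proof}

\begin{lemma}\label{lem:cpt}
Let $A$ be a finite polyhedron, $A_0$ a subpolyhedron and $\kappa>0$. There exists $\kappa'$ such that, if $H\in C(A,\N)$ is $\kappa$-Lipschitz on $A_0$, then some $\kappa'$-Lipschitz map $H':A\to\N$ agrees with $H$ on $A_0$. If $A=[0,1]^i$, $A_0=\partial A$ and $\pi_i(\N)$ is finite, we can take $H'$ homotopic to $H$ relative to $A_0$.
\end{lemma}

\begin{proof}
By the Arzel\`a--Ascoli theorem, the set of $\kappa$-Lipschitz maps $A_0\to\N$ that extend continuously to $A$ contains a finite $\delta$-net. For each element $g$ of the net, fix a Lipschitz extension. In the second situation, fix one in each of the finitely many relative homotopy classes of extensions of $g$.

Given $H$, choose $g$ in the net with $|H-g|\le\delta$ on $A_0$. Extend $H|_{A_0}-g$ to a $C\kappa$-Lipschitz map $\psi:A\to\R^\nu$ with $|\psi|\le\delta$. Put $H'=\Pi(H_0+\psi)$, where $H_0$ is one of the fixed extensions of $g$. In the second situation, take $H_0$ in the class of $\Pi(H-\psi)$. Then $H'$ is homotopic relative to $A_0$ to $\Pi(\Pi(H-\psi)+\psi)$, which is $4\delta$-close to $H$.
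\end{proof}

We end this section with two standard constructions.

\emph{Retraction.} Let $X$ be a locally finite complex of convex cells which, with their barycentric subdivisions, have finitely many shapes up to dilation. Let $Y\supset X^{(i)}$ be a subcomplex. Let $\Sigma$ be the union of the simplices of the barycentric subdivision that have no vertex in $Y$. These simplices have dimension at most $\dim X-i-1$. If $y\notin\Sigma$ has barycentric coordinates $\lambda_a$ with respect to the vertices $c_a$, set
\[
\Ret(y)=\frac1\lambda\sum_{c_a\in Y}\lambda_ac_a,\qquad\text{where }\lambda=\sum_{c_a\in Y}\lambda_a.
\]
This is a retraction of $X\setminus\Sigma$ onto $Y$ that preserves each cell. On a cell $E\not\subset Y$ of size $r_E$, we have $|D\Ret|\le C/\lambda$ and $\dist(y,\Sigma\cap E)\le C\lambda r_E$. So, if $f:Y\to\N$ is $C/r_E$-Lipschitz on each cell $E$ of $Y$, then
\begin{equation}\label{ret}
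|D(f\circ\Ret)(y)|\le\frac C{\min(r_E,\dist(y,\Sigma\cap E))}\qquad\text{along each cell $E$ of $X$.}
\end{equation}

\emph{Smoothing.} Let $\rho\ge0$ be bounded and Lipschitz, and let $\varepsilon>0$ be small. There is a smooth partition of unity $(\eta_a)$ on $\{\rho>0\}$, subordinate to balls $B(z_a,\varepsilon\rho(z_a))$ of bounded overlap, with $|D^i\eta_a|\le C_i\rho^{-i}$ \cite[\S1.4]{Hor}. Suppose that $W:\{\rho>0\}\to\N$ oscillates by at most $\delta$ on each of these balls. This holds for small $\varepsilon$ if $|DW|\le C/\rho$. Then $\widetilde W=\sum_a\eta_aW(z_a)$ satisfies
\begin{equation}\label{smooth}
|\widetilde W-W|\le\delta,\qquad|D^i\widetilde W|\le C_i\rho^{-i}\quad(i\ge0).
\end{equation}
On the boundary, such bounds give Besov estimates. If $|D^iu|\le C_i\rho^{-i}$ for all $i\ge0$, then $|\Delta_h^ku(x)|\le C\min(1,|h|/\rho(x))^k$. Hence, if $u$ equals a constant $b$ outside a fixed ball $B\subset\R^n$ of radius at least $1$,
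\begin{equation}\label{rhobesov}
\|u-b\|^p_{B^\sigma_{p,p}}\le C\int_{2B}\rho^{-\alpha}.
\end{equation}
The same estimate holds on $\Gamma$, with the integral taken over $\Gamma$.

\section{Obstructions}\label{sec:obs}

When $j=0$, all the conditions in Theorems \ref{thm:U}--\ref{thm:M} hold automatically. We therefore assume $\alpha\ge1$, and we put
\[
\beta=\min(q,\alpha+1)>\alpha .
\]
In case (W), $\X$ embeds in $W^{(\alpha+1)/p,p}$ if $\gamma\ge0$, and in $W^{k,p}$ if $\gamma<0$. By (L2) and (L3), every $U\in\X(\Omega,\N)$ thus satisfies, in both cases (U) and (W),
\begin{equation}\label{low}
\E_\beta(U)\le C(1+[U]_\X^p),\qquad\E_q(U)<\infty\text{ locally in the interior}.
\end{equation}
Since $\beta>1$, if the trace $u$ of $U$ is smooth near some point, then $U$, extended by $u(x)$ for $t<0$, has finite energy $\E_\beta$ near that point.

\begin{proposition}\label{prop:top}
If $\X(\M,\N)$ has the extension property, then \eqref{ext} holds. If the extension property holds on the cylinder, $j<n$ and $\ell>j$, then $\pi_j(\N)$ is trivial.
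\end{proposition}

\begin{proof}
Let $g:(\partial\M)^{(j)}\to\N$ be continuous. Its extendability depends only on its homotopy class, so we take it Lipschitz. Let $\Ret$ be the retraction of $\partial\M\setminus\Sigma$ onto the $j$-skeleton. Smooth $g\circ\Ret$ with $\rho=\min(1,\dist(\cdot,\Sigma))$ and compose with $\Pi$. The resulting map $u$ is smooth outside $\Sigma$ and $2\delta$-close to $g$ on the skeleton. Since $\Sigma$ has codimension at least $j+1>\alpha$, we have $u\in B^\sigma_{p,p}$ by \eqref{rhobesov}. Let $U\in\X(\M,\N)$ be an extension, continued by $u(x)$ for $t<0$.

Put $i=\min(j,\ell-1)$, so that $i+1\le\beta$. Identify $\M\cap\{t\ge1\}$ with $\M$, and let $A_1$ be its $\ell$-skeleton. Let $A_0=(\partial\M)^{(i)}\times[-1,1]$. We apply Lemma \ref{lem:gen}(i) to $U\circ\varpi$, with the exponent $\beta$ near $A_0$ and the exponent $q$ near $A_1$. For suitable small $\xi$ and $r$, the map $\Pi\circ(U\circ\varpi)_r(\cdot+\xi)$ sends $A_0\cup A_1$ continuously into $\N$, and it is $\delta$-close to $u$ on $(\partial\M)^{(i)}\times\{-1\}$. So the restriction of $g$ to $(\partial\M)^{(i)}$ extends to $\M^{(\ell)}$. If $i=j$, we are done. Otherwise $\ell=j$, and we may redefine the extension to be $g$ on the $j$-simplices of $\partial\M$.

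On the cylinder, take $g\in C^\infty(\Sph^j,\N)$ and $u(x',x'')=g(x'/|x'|)$, with $x'\in\R^{j+1}$. Let $D$ be the closed disc of radius $1/2$ in $\R^{j+1}\times\{0\}$. The same argument on $(\partial D\times[-\frac12,\frac12])\cup(D\times\{\frac12\})$, whose dimension is $j+1\le\beta$, shows that $g$ is homotopic to a constant.
\end{proof}

\begin{proposition}\label{prop:ana}
If $\alpha<n$ and $\pi_i(\N)$ is infinite for some $1\le i\le j-1$, then the extension property fails, both on the cylinder and on $\M$.
\end{proposition}

\begin{proof}
Note that $i+1\le\alpha<\beta$. Fix $b\in\N$. For $\mathfrak a\in\pi_i(\N,b)$, let $e(\mathfrak a)$ be $1$ plus the infimum of $\E_\beta(w,\B^i)$ over the continuous maps $w$ that equal $b$ on $\partial\B^i$ and represent $\mathfrak a$. On balls of radius $r$, Morrey's inequality reads
\begin{equation}\label{morrey}
(\osc_Bw)^P\le Cr^{\beta-i}\E_\beta(w,B).
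\end{equation}
By the Arzel\`a--Ascoli theorem, $e$ is unbounded on the infinite group $\pi_i(\N,b)$.

\emph{A boundary datum of small norm.} Choose $w$ in the class $\mathfrak a$ with energy at most $e(\mathfrak a)$, and extend it by $b$. Since $\beta>1$, we have $\E_\beta(w,\R^i)\le Ce(\mathfrak a)$. The function
\[
\rho(z)=\sup\{r\le1:\ \osc_{B(z,r)}w\le\delta\}
\]
is positive and $1$-Lipschitz. If $\rho(z)<r\le1$, then $\E_\beta(w,B(z,r))\ge cr^{i-\beta}$ by \eqref{morrey}. Vitali's lemma gives $|\{\rho<r\}|\le Cr^\beta e(\mathfrak a)$. So, on any fixed ball,
\[
\int\rho^{-\alpha}\le C+C\int_0^1\min(1,r^\beta e(\mathfrak a))\,r^{-\alpha-1}\,dr\le Ce(\mathfrak a)^{\alpha/\beta}.
\]
The smoothed map $v=\Pi\circ\widetilde w$ equals $b$ outside $B(0,2)$ and represents $\mathfrak a$. For $(x',x'')\in\R^{i-1}\times\R^{n-i+1}$, set $u_{\mathfrak a}(x',x'')=v(x',|x''|-5)$. By \eqref{rhobesov},
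\begin{equation}\label{upper}
\|u_{\mathfrak a}-b\|^p_{B^\sigma_{p,p}}\le Ce(\mathfrak a)^{\alpha/\beta}.
\end{equation}

\emph{Its extensions have large norm.} Let $U$ be an $\N$-valued extension of $u_{\mathfrak a}$ of class $\X$ on the box $(-10,10)^n\times(0,10)$. For $\omega\in\Sph^{n-i}$, consider $U_\omega(z,t)=U(z',(z_i+5)\omega,t)$ on the upper half-ball of radius $4$ in $\R^{i+1}$. For almost every $\omega$, this map has finite energy $\E_\beta$ and trace $v$. Since $\beta>i+1$, it is continuous up to $t=0$. Its restriction to each half-sphere of radius $r\in(3,4)$ therefore equals $b$ on the equator and represents $\mathfrak a$. The energy of this restriction is at least $c(e(\mathfrak a)-1)$. We integrate in $r$ and $\omega$, and use the Fubini property of fractional Sobolev spaces and \eqref{low}. This gives
\begin{equation}\label{lower}
[U]_\X^p\ge c\,e(\mathfrak a)-C.
\end{equation}

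\emph{Gluing.} We proceed as in \cite{Bet,MonVS}. Choose classes $\mathfrak a_l$ such that $e_l=e(\mathfrak a_l)\to\infty$ fast, and define $\lambda_l$ by $\lambda_l^{n-\alpha}e_l=1$. The sum of the $\lambda_l$ is as small as we like, so we can place disjoint copies of the box, dilated by the factors $\lambda_l$, in one boundary chart. Let $u$ be the rescaled copy of $u_{\mathfrak a_l}$ on the bottom of the $l$-th box, and $b$ elsewhere. Under these dilations, the $p$-th powers of the seminorms of $\X$ and $B^\sigma_{p,p}$ are multiplied by $\lambda_l^{n-\alpha}$. By \eqref{upper},
\[
\|u-b\|_{B^\sigma_{p,p}}\le C\sum_le_l^{(\alpha/\beta-1)/p}<\infty.
\]
By \eqref{lower}, an extension would satisfy $[U]_\X^p\ge\sum_l(c-C/e_l)=\infty$ in the chart.
\end{proof}

Propositions \ref{prop:top} and \ref{prop:ana} prove the necessity of the conditions in Theorems \ref{thm:U}--\ref{thm:M}.

\section{Construction of extensions}\label{sec:con}

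The following statement contains all the geometry. It involves the function spaces only through $\alpha$ and $q$.

\begin{proposition}\label{prop:main}
Assume that $\alpha<n$, that $\pi_1(\N),\dots,\pi_{j-1}(\N)$ are finite, and that \eqref{ext} holds. Let $u:\partial\M\to\N$ satisfy $\E_\alpha(u)<\infty$. There exist a $C$-Lipschitz function $\rho$ on $\M$ with $0\le\rho\le t$, and a locally Lipschitz map $W:\{\rho>0\}\to\N$ with $|DW|\le C/\rho$, such that
\begin{equation}\label{main}
\int_{\{\rho<t\}}\rho^{-q}\,t^{q-\alpha-1}+\int_{\{t<1\}}|W-u|^P\,t^{-\alpha-1}\le C(1+\E_\alpha(u)).
\end{equation}
If \eqref{ext} holds with $\M$ in place of $\M^{(\ell)}$, then $\rho$ can be taken positive in the interior of $\M$.
\end{proposition}

\begin{proof}
Under the last assumption, we set $\ell=\infty$ throughout the proof. If $\ell>j$, then $\pi_j(\N)$ is trivial. Indeed, for $j\ge1$, apply \eqref{ext} to maps that are constant outside one facet of a $(j+1)$-simplex of $\partial\M$. We first construct $W$ and $\rho$ in a neighbourhood of $\M$ in $\R^d\times(0,\infty)$.

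\medbreak
\emph{Step 1. The Whitney complex and its good cubes.} Let $R=20\sqrt d$. Let $K$ and $K'$ be the unions of the cubes of the unit grid of $\R^d$ at distance at most $R$ and $3R$ from $\partial\M$, respectively. Let $T$ be the union of the cubes of the unit grid of $\R^d\times[2,\infty)$ at distance at most $R$ from $\M$. Its bottom is $K\times\{2\}$.

We divide $X_0=K\times(0,2]$ into the cells $F\times[r,2r]$ and $F\times\{2r\}$, where $r\le1$ is dyadic and $F$ is a face of the grid of mesh $r$ in $K$. We call $r$ the mesh of these cells. The cells of dimension $d+1$ are the \emph{Whitney cubes}. Then $X=X_0\cup T$ is a locally finite complex, independent of $u$. Skeleta of dimension $-1$ are empty.

Apply Lemma \ref{lem:gen} to $u\circ\varpi'$ with the exponent $\alpha$. We use (ii) on $K'$ with $i=j-1$ (if $j\ge1$), and (i) on each of the countably many dyadic faces of dimension at most $j$. Choose $\xi\in[0,1]^d$ for which all the conclusions hold. Until Step 5, $u$ stands for $u\circ\varpi'(\cdot+\xi)$.

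The map $w(x,t)=u^*(x)$ is continuous on $X_0^{(j-1)}$. It extends continuously to $X_0^{(j)}$. Indeed, if $E$ is a $j$-cell, then for small dyadic $r$ the map $(x,t)\mapsto\Pi(u_r(x))$ sends $E$ continuously into $\N$ and is $\delta$-close to $w$ on $\partial E$. For the same reason, the restriction of $u^*$ to the $(j-1)$-skeleton of the unit grid of $K'$ extends to a continuous map $g:K'^{(j)}\to\N$.

We call a Whitney cube $Q$ \emph{good} if $r_Q\le1/2$ and
\[
\dist(u_t(x),\N)\le\delta\ \text{ on }Q,\qquad|u_t(x)-w(x,t)|\le\delta\ \text{ on }Q\cap X_0^{(j-1)}.
\]
Otherwise $Q$ is \emph{bad}. By \eqref{om1}, \eqref{om2} and Lemma \ref{lem:gen}(ii),
\begin{equation}\label{bad}
\sum_{Q\text{ bad}}r_Q^{d-\alpha}\le C(1+\E_\alpha(u)).
\end{equation}
Let $G$ be the union of the good cubes. It does not meet $T$.

\medbreak
\emph{Step 2. A Lipschitz map on a skeleton.} Let
\[
Y=G\cup X_0^{(\min(\ell,j+1))}\cup T^{(\ell)}.
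\]
We construct a map $f:Y\to\N$ that equals $\Pi(u_t(x))$ on $G$ and is $C/r_E$-Lipschitz on each cell $E$. On $G$ this bound holds because $u$ is bounded.

On $G^{(j-1)}$, the map $\Pi(u_t(x))$ is $2\delta$-close to $w$, hence homotopic to it. By homotopy extension, $w$ is homotopic to a map $f:X_0^{(j)}\to\N$ equal to $\Pi(u_t(x))$ on $G^{(j-1)}$. We redefine $f$ on the $j$-cells of $G$, and define it on the rest of $G$, by this same formula. Then $f$ is continuous on $G\cup X_0^{(j)}$.

Successively for $i=1,\dots,j-1$, we apply the second part of Lemma \ref{lem:cpt} to each rescaled $i$-cell of $X_0$ not contained in $G$. Each time, we extend the resulting homotopy to $G\cup X_0^{(j)}$, keeping it stationary on $G\cup X_0^{(i-1)}$. After these finitely many stages, $f$ satisfies the required bound on $G\cup X_0^{(j-1)}$, and it is still continuous on $G\cup X_0^{(j)}$. Its restriction to $K^{(j-1)}\times\{2\}$ is homotopic to $g|_{K^{(j-1)}}$.

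We claim that this restriction extends to $T^{(\ell)}$. Identify $K$ with $K\times\{2\}$, and $\M\cap\{t\ge2\}$ with $\M$. Let $\Phi:\partial\M\to K'$ and $\Psi:(T,K)\to(\M,\partial\M)$ be cellular approximations of the inclusion and of $\varpi$. By \eqref{ext}, the map $g\circ\Phi$ on $(\partial\M)^{(j)}$ has an extension $H$ to $\M^{(\ell)}$. The segments $[x,\varpi'(x)]$ with $x\in K$ lie in $K'$, so $\Phi\circ\Psi|_K$ is homotopic to the inclusion of $K$ in $K'$. The homotopy can be taken cellular, and it then keeps $K^{(j-1)}$ inside $K'^{(j)}$. So $H\circ\Psi$, which is defined on $T^{(\ell)}$, is homotopic to $g$ on $K^{(j-1)}$. This proves the claim.

By Lemma \ref{lem:cpt}, the extension to $T^{(\ell)}$ can be taken $C$-Lipschitz. We use it to define $f$ on $T^{(\ell)}$, overwriting $f$ on the $j$-cells of $K\times\{2\}$. On each $j$-cell not contained in $G\cup T$, we replace $f$ by a map with the same boundary values and the required bound, by the first part of Lemma \ref{lem:cpt}. If $\ell>j$, then $\pi_j(\N)$ is trivial, so $f$ extends to the remaining $(j+1)$-cells. The same lemma gives the required bound there.

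\medbreak
\emph{Step 3. The case $\ell\le j+1$.} For any $\ell$, let $\Ret:X\setminus\Sigma\to Y$ be the retraction, and set $W_0=f\circ\Ret$. Each simplex of $\Sigma$ lies in $T$ or in a bad cube, and each cube contains a bounded number of them. On $G$, we have $|W_0-u|\le2|u_t-u|$. Jensen's inequality on $G$ and \eqref{bad} elsewhere give
\begin{equation}\label{close}
\int_{X_0}|W_0-u|^Pt^{-\alpha-1}\le C(1+\E_\alpha(u)).
\end{equation}

If $\ell\le j+1$, we take $W=W_0$ and $\rho=\min(t,4\dist(\cdot,\Sigma))$. By \eqref{ret}, $|DW|\le C/\rho$. The simplices of $\Sigma$ have codimension at least $\ell+1>q$. Hence a simplex in a cube of mesh $r$ contributes at most $Cr^{d-\alpha}$ to the first integral in \eqref{main}. By \eqref{bad} and \eqref{close}, the estimate \eqref{main} holds on $X$.

\medbreak
\emph{Step 4. The case $\ell\ge j+2$.} Now $\Sigma_0=\Sigma\cap X_0$ consists of simplices of dimension at most $d-j-1$. On $X_0$, we have $|DW_0|\le C/\rho_0$, where $\rho_0=\min(t,\dist(\cdot,\Sigma_0))$. We shall precompose $W_0$ with a map that avoids $\Sigma_0$ below the level $t=2$.

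The simplices of dimension at most $d$ in the barycentric subdivision of $X_0$ have finitely many directions. Fix a vector $\mathbf e=(\theta,1)$, with $|\theta|\le1$, that is parallel to none of them. For $y=(x,t)$, let $y_\tau=y+(\tau-t)\mathbf e$ be the point at height $\tau$ on the oblique line through $y$. For each $y$ and each simplex $\Delta$ of $\Sigma_0$, there is then a number $\tau_0$ such that
\begin{equation}\label{transv}
\dist(y_\tau,\Delta)\ge c|\tau-\tau_0|\qquad\text{for all }\tau.
\end{equation}

For each Whitney cube $Q$ of the slab $\R^d\times(0,2]$, let $Q^*$ be the part of the slab that lies in the concentric closed cube of side $5r_Q/4$. Let $(\varphi_Q)$ be a partition of unity with $\varphi_Q$ supported in $Q^*$ and $|D\varphi_Q|\le C/r_Q$. We call $Q$ \emph{exposed} if
\[
\dist(y_\tau,\Sigma_0)\le r_Q/2\qquad\text{for some }y=(x,t)\in Q^*\text{ and }\tau\in[t,2].
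\]
In that case $\tau_Q$ denotes the largest such $\tau$; otherwise $\tau_Q=0$. Put
\[
h_Q(y)=\max(t,\tau_Q),\qquad\Lambda_Q=\log^2(3+\tau_Q/r_Q).
\]
Since $t\le17r_Q/8$ on $Q^*$, we have
\begin{equation}\label{safe}
y\in Q^*\text{ and }h_Q(y)<2\quad\Longrightarrow\quad\rho_0(y_\tau)\ge t/5\ \text{ for all }\tau\in[h_Q(y),2].
\end{equation}

\emph{There are few exposed cubes.} Let $Q$ be exposed. For some $y\in Q^*$, the point $y_{\tau_Q}$ lies within $r_Q/2$ of a simplex $\Delta$ of $\Sigma_0$, contained in a bad cube $B$. Since $\tau_Q\ge7r_Q/8$, the mesh $r_B$ is comparable with $\tau_Q$, and $r_Q\le Cr_B$. Moreover, $Q$ lies within $Cr_Q$ of the projection of $\Delta$ along $\mathbf e$ onto $\{t=0\}$. For a given $B$, at most $C(r_B/r)^{d-j-1}$ cubes of mesh $r$ arise in this way. Since $j+1>\alpha$,
\begin{equation}\label{exposed}
\sum_{Q\text{ exposed}}\Lambda_Q^q\,r_Q^{d-\alpha}\le C\sum_{B\text{ bad}}r_B^{d-\alpha}\sum_{r\le Cr_B}\Bigl(\frac r{r_B}\Bigr)^{j+1-\alpha}\log^{2q}\Bigl(3+\frac{r_B}r\Bigr)\le C(1+\E_\alpha(u)).
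\end{equation}

\emph{The height function.} Let $\mu(y,\tau)=\max(t,\rho_0(y_\tau))$, and define $h(y)$ on the slab by
\begin{equation}\label{height}
\sum_Q\varphi_Q(y)\int_{h_Q(y)}^{h(y)}\frac{d\tau}{\mu(y,\tau)}=0.
\end{equation}
Let $h_-(y)$ and $h_+(y)$ be the least and the greatest of the $h_Q(y)$ with $y\in Q^*$. The left-hand side of \eqref{height} is locally Lipschitz in $y$, and its derivative with respect to $h$ is $1/\mu\ge1/2$. So $h$ is well defined and locally Lipschitz, and $t\le h_-\le h\le h_+\le2$. We differentiate \eqref{height}, using $|D\varphi_Q|\le C/t$, $|Dh_Q|\le1$, $|D_y\mu|\le C$ and $\mu\ge t$. Almost everywhere, this gives
\begin{equation}\label{Dh}
\frac{|Dh(y)|}{\mu(y,h(y))}\le C\,\frac{\Lambda(y)}t,\qquad\text{where }\Lambda(y)=1+\int_t^{h_+(y)}\frac{d\tau}{\mu(y,\tau)}.
\end{equation}
Consider the part of the oblique line with $\tau\in[r,2r]$. Only a bounded number of simplices of $\Sigma_0$ come within $r/2$ of it. By \eqref{transv} and $\mu\ge t$, it contributes at most $C\log(3+r/t)$ to $\Lambda(y)$. Summing over dyadic $r$, we get
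\begin{equation}\label{Lambda}
\Lambda(y)\le C\log^2(3+h_+(y)/t)\le C\max\{\Lambda_Q:\ y\in Q^*\}.
\end{equation}

\emph{The map $W$.} At the points within distance $R/2$ of $\M$, whose oblique lines stay in $X_0$ up to the level $2$, we set
\[
W(y)=W_0(y_{h(y)})\ \text{ if }t\le2,\qquad W(y)=W_0(y)\ \text{ if }t\ge2.
\]
The two definitions agree for $t=2$. If $h(y)<2$, then $h_-(y)<2$, and \eqref{safe} gives $\rho_0(y_{h(y)})\ge\mu(y,h(y))/5$. So $W$ is Lipschitz near $y$. By \eqref{Dh}, $|DW|\le C\Lambda/t$ almost everywhere on $\{h<2\}$.

On $\{h=2\}$, we have $W(y)=W_0(y_2)$. Thus $W$ is defined and locally Lipschitz outside
\[
\Sigma'=(\Sigma\cap T)\cup\{y:\ t\le2,\ y_2\in\Sigma\}.
\]
Almost everywhere on $\{h=2\}$, the derivative of $W$ is that of $y\mapsto W_0(y_2)$. Applying \eqref{ret} to the cells of $T$, including those of $K\times\{2\}$, we obtain $|DW|\le C/\min(1,\dist(\cdot,\Sigma'))$ almost everywhere on $\{h=2\}\cup\{t\ge2\}$.

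Define the $4$-Lipschitz function
\[
\rho(y)=\min\Bigl\{t,\ \dist(y,\Sigma'),\ \inf_{Q\text{ exposed}}\bigl(r_Q/\Lambda_Q+4\dist(y,Q^*)\bigr)\Bigr\}.
\]
The preceding bounds and \eqref{Lambda} give $|DW|\le C/\rho$. The term coming from a cube $Q$ can be smaller than $t$ only on a set of measure at most $Cr_Q^{d+1}$, on which $t$ is comparable with $r_Q$. Hence $\rho>0$ outside $\Sigma'$, and these terms contribute at most a multiple of \eqref{exposed} to the first integral in \eqref{main}.

The set $\Sigma'$ does not depend on $u$, and it is empty if $\ell=\infty$. It is a finite union of pieces of affine subspaces of codimension at least $\ell+1>q$, and those below the level $2$ are parallel to $\mathbf e$. So $\dist(\cdot,\Sigma')^{-q}$ is integrable, and its integrals over the horizontal slices with $t\le1$ are bounded. Since $q>\alpha$, its contribution to \eqref{main} is at most $C$.

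Finally, in the slab, $W=W_0$ outside the sets $Q^*$ with $Q$ exposed. By \eqref{close} and \eqref{exposed}, the estimate \eqref{main} holds in the $R/2$-neighbourhood of $\M$.

\medbreak
\emph{Step 5. Restriction to $\M$.} Undo the translation by $\xi$. We now have $W$ and $\rho$ in the $2$-neighbourhood $O$ of $\M$ in $\{t>0\}$, and \eqref{main} holds on $O$ with $u\circ\varpi'$ in place of $u$. For $z\in\M$ and $\zeta\in\R^{d+1}$ with $|\zeta|\le1$, let $\iota_\zeta(z)$ be the sum of $z$ and the component of $\zeta$ normal to $\M$ at $z$. The maps $\iota_\zeta$ are uniformly Lipschitz, they satisfy $\varpi\circ\iota_\zeta=\mathrm{id}$, and they preserve $t$ in the collar. In tubular coordinates, we see that
\[
\int_{|\zeta|\le1}\int_\M Z\circ\iota_\zeta\,d\zeta\le C\int_OZ\qquad\text{for every Borel }Z\ge0.
\]
For a suitable $\zeta$, the map $W\circ\iota_\zeta$ and the function $\min(t,\rho\circ\iota_\zeta)$ therefore have the required properties.
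\end{proof}

We now combine $W$ with the linear extension, which carries the higher regularity of the datum. Fix $\Theta\in C_c^\infty(\R^\nu,\R^\nu)$ such that $|\Theta|\le4\delta$ and $\Theta(z)=z$ for $|z|\le3\delta$.

\begin{proof}[Proof of Theorem \ref{thm:M}]
Only sufficiency remains. Assume first that $\alpha<n$. Let $V$ be given by Lemma \ref{lem:V}, let $W$ and $\rho$ be given by Proposition \ref{prop:main}, and let $\widetilde W$ be as in \eqref{smooth}. The set $\{\rho=0\}$ is negligible by \eqref{main}. On its complement, define the smooth $\N$-valued map
\[
U=\Pi\bigl(\widetilde W+\Theta(V-\widetilde W)\bigr).
\]
The difference $Z=U-\Pi\circ V$ vanishes outside the relatively closed set $S=\{|V-\widetilde W|\ge3\delta\}$. Since $\rho\le t$,
\begin{equation}\label{Z}
|D^iZ|\le C_i\,\rho^{-i}\,\mathbf 1_S\qquad(i\ge0).
\end{equation}
At each point of $S$ with $t<1$, we have $|V-u|\ge\delta$ or $|W-u|\ge\delta$. Treating $\{\rho<t\}$ and $\{\rho=t\}$ separately, we deduce from Lemma \ref{lem:V} and \eqref{main} that
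\begin{equation}\label{J}
\int_S\rho^{-q}\,t^{q-\alpha-1}\le C\bigl(1+\|u\|^p_{B^\sigma_{p,p}}\bigr).
\end{equation}

Let $Z'$ be a smooth function that vanishes near $\{\rho=0\}$ and satisfies \eqref{Z} with some set $S'$ in place of $S$. We claim that
\begin{equation}\label{Zprime}
\|Z'\|_\X^p\le C\int_{S'}\rho^{-q}\,t^{q-\alpha-1}.
\end{equation}
In case (W) this is immediate, since $q-\alpha-1=\gamma$ and $q=kp$. In case (U), we have $q-\alpha-1=0$ and $q=sp$, and only the Gagliardo seminorm of $g=D^{\fl s}Z'$, for non-integer $s$, needs an argument. Working in a chart, we may by symmetry restrict the double integral to the pairs $(y,z)$ with $|g(z)|\le|g(y)|$ and $g(y)\ne0$. For such pairs, $y\in S'$ and
\[
|g(y)-g(z)|\le C\rho(y)^{-\fl s}\min\bigl(1,|y-z|/\rho(y)\bigr).
\]
Integration in $z$ gives $C\rho(y)^{-sp}$, which proves \eqref{Zprime}.

Let $Z_\varepsilon=\sum_{\rho(z_a)\ge\varepsilon}\eta_aZ$, where $(\eta_a)$ is the partition of unity used for the smoothing. For $\varepsilon'<\varepsilon$, apply \eqref{Zprime} to $Z_{\varepsilon'}-Z_\varepsilon$, with $S'=S\cap\{\rho\le C\varepsilon\}$. By \eqref{J}, the functions $Z_\varepsilon$ converge in $\X$, and their limit is $Z$. They vanish near the boundary, so $Z$ has zero trace. Hence $U=\Pi\circ V+Z$ belongs to $\X$ and has trace $u$. The estimate \eqref{affine} follows from Lemma \ref{lem:V}, \eqref{J} and \eqref{Zprime}.

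If $\alpha\ge n$, then $\dist(V,\N)\le\delta$ for $t\le t_0$, where $t_0>0$ depends on $u$. Put $W=\Pi\circ V$ there. Identify $\{t\ge t_0\}$ with $\M$. Since $\ell\ge j\ge n$, condition \eqref{ext} provides a Lipschitz extension $f$ of $W(\cdot,t_0)$ to the $\ell$-skeleton. Put $W=f\circ\Ret$ on $\{t\ge t_0\}$, and $\rho=\min(t,\dist(\cdot,\Sigma))$. Then $|DW|\le C/\rho$ and the integrals in \eqref{main} are finite, with constants depending on $u$. We conclude as before.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:U} and \ref{thm:W}]
Again only sufficiency remains. If $\alpha\ge n$, take $U(x,t)=\Pi(V(x,t_0t))$ with $t_0$ small.

Assume $\alpha<n$, and let $\M$ be the closed $m$-ball. We check \eqref{ext} for a map $g$ on $(\partial\M)^{(j)}$. Recall that, for $i<n$, the inclusion of $(\partial\M)^{(i)}$ in $(\partial\M)^{(i+1)}$ is homotopic to a constant.
\begin{itemize}
\item If $\pi_j(\N)$ is trivial, then $g$ extends to $(\partial\M)^{(j+1)}$. It is thus homotopic to a constant, and it extends to all of $\M$.
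\item If $\ell=j$, the restriction of $g$ to $(\partial\M)^{(j-1)}$ is homotopic to a constant, so it extends to $\M^{(j)}$. We redefine this extension to be $g$ on the $j$-simplices of $\partial\M$.
\end{itemize}

Identify $\B^n$ with a hemisphere of $\partial\M$, and the cylinder with the part of the collar above it. The even reflection of $u$ across the equator has energy $\E_\alpha$ at most $C\E_\alpha(u)$. Apply Proposition \ref{prop:main} to this reflection, and restrict $\rho$, $W$ and $\widetilde W$ to the cylinder. With $V$ given by Lemma \ref{lem:V} on the cylinder, the previous proof applies unchanged. When $\pi_j(\N)$ is trivial, $\rho$ is positive for $t>0$, so $U$ is smooth in the open cylinder.
\end{proof}

\section{Normal derivatives}

\begin{proof}[Proof of Theorem \ref{thm:C}]
If $U\in W^{k,p}$, then for almost every $x$ the function $f=U(x,\cdot)$ belongs to $W^{k,p}(0,1)\subset C^{k-1}[0,1]$, and $f^{(i)}(0)=\tr\partial_t^iU(x)$ for $i\le k-1$.

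\emph{Necessity.} Condition a) is clear. For c), compose the Taylor polynomial of $f$ with $\Pi$. The Sobolev regularity in b) comes from the linear theory. For $0<h\le1$, Taylor's formula and the equivalence of norms on polynomials give
\[
|f^{(i)}(0)|\le C\bigl(h^{-i}\|f\|_\infty+h^{k-i-1/p}\|f^{(k)}\|_p\bigr).
\]
Taking $h^{-(k-1/p)}=1+\|f^{(k)}\|_p$, we get $|v_i(x)|^{(kp-1)/i}\le C(1+\|f^{(k)}\|_p^p)$. It remains to integrate in $x$.

\emph{Sufficiency.} Fix $1\le i\le k-1$ and a compactly supported function $z\in W^{k-i-1/p,p}\cap L^{(kp-1)/i}$ on $\R^n$. We construct a \emph{bounded} function $Z\in W^{k,p}(\R^n\times(0,1))$ such that, for $l\le k-1$, the trace of $\partial_t^lZ$ is $z$ if $l=i$ and $0$ otherwise.

Let $\phi\in C_c^\infty(\R^n)$ now have integral $1$ and vanishing moments of orders $1,\dots,k$. The classical extension $Z_0=t^i(\phi_t*z)/i!$ belongs to $W^{k,p}$ by (L1) and has the required traces. Put
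\[
a=t^i\,\psi_t*|z|,\qquad\text{where }\psi(x)=(1+|x|^2)^{-n}.
\]
Then $|D^lZ_0|+|D^la|\le C_lt^{-l}a$ for $l\ge0$, and $a\le Ct^iMz$, where $M$ is the maximal operator. Take a smooth function $\chi:[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$, and set $Z=\chi(a)Z_0$. This function is bounded, and
\[
|D^lZ|\le|D^lZ_0|+Ct^{-l}\mathbf 1_{\{1\le a\le2\}}.
\]
Since $(kp-1)/i>1$, the maximal theorem gives
\[
\int_{\{a\ge1\}}t^{-kp}\le\int_{\R^n}\int_{(CMz(x))^{-1/i}}^\infty t^{-kp}\,dt\,dx\le C\int_{\R^n}|z|^{(kp-1)/i}<\infty.
\]
So $Z\in W^{k,p}$. For almost every $x$, we have $Z(x,t)=Z_0(x,t)$ for small $t$. Hence $Z$ and $Z_0$ have the same traces.

Let now $U_0\in W^{k,p}(\Omega,\N)$ have trace $v_0$. By b) and the necessity part, each difference $v_i-\tr\partial_t^iU_0$ belongs to $W^{k-i-1/p,p}\cap L^{(kp-1)/i}$. We extend these differences to $\R^n$, or localize them in charts, and add up the functions constructed above. This gives a bounded $Z\in W^{k,p}(\Omega,\R^\nu)$ with zero trace such that $\tr\partial_t^i(U_0+Z)=v_i$ for $0\le i\le k-1$. Set
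\[
U=\Pi(U_0+\Theta(Z)).
\]
By the Gagliardo--Nirenberg inequalities, $W^{k,p}\cap L^\infty$ is stable under composition with smooth maps, so $U\in W^{k,p}(\Omega,\N)$. For almost every $x$, we have $\Theta(Z(x,t))=Z(x,t)$ for small $t$. Thus $U(x,\cdot)$ has the same derivatives at $0$, up to the order $k-1$, as $\Pi\circ c=c$, where $c$ is the curve given by c). These derivatives are the $v_i(x)$.
\end{proof}

\end{document}
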